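# Laver's period theorem is equivalent to the 1-consistency of huge cardinals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Laver deduced from a rank-into-rank axiom that the period of the first row of the Laver tables tends to infinity. It has been open whether ZFC proves this. We show that it does not, if ZFC is consistent, and we determine the exact strength of the statement. It is equivalent to the 1-consistency of ZFC with the axioms "there is an $n$-huge cardinal", $n=1,2,\dots$. The associated growth function eventually dominates every provably total computable function of that theory.

## 1. Introduction

The Laver table $A_n$ is $\mathbb Z/2^n$ with the unique operation $*$ such that
$$a*1=a+1,\qquad a*(b*c)=(a*b)*(a*c).$$
Its rows are periodic. For $n=0,1,2,\dots$ the row of $1$ has period $1,1,2,4,4,8,8,8,8,16,\dots$. Consider the statement

> **(L)** The period of the row of $1$ in $A_n$ tends to infinity with $n$.

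Put $F(0)=0$, and let $F(n+1)$ be the largest $m$ such that this period in $A_m$ is at most $2^{F(n)}$. Then (L) says that $F$ is total. This is Dougherty's function counting critical points, and it begins $0,1,2,4$.

### Previous results

*Upper bounds.* Laver [La], using a theorem of Steel, proved (L) from a nontrivial elementary embedding $V_\lambda\to V_\lambda$. He later observed that it suffices to have an $n$-huge cardinal for every $n$; see [DJ, §9].

*Lower bounds.* Dougherty [Do1] showed that $F$ outgrows all primitive recursive functions. Dougherty and Jech [DJ] deduced that primitive recursive arithmetic does not prove (L). Qi [Qi] showed that $F$ dominates the provably total computable functions of Peano arithmetic. This is the best previous lower bound; see also [AI, §5].

Dehornoy [De1] removed the large cardinals from Laver's solution of the word problem for left distributivity. Dougherty [Do2] proposed a program for removing them from (L). We show that they cannot be removed.

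### New results

Let HUGE be ZFC with the axiom "there is an $n$-huge cardinal" for each numeral $n$. A theory is *1-consistent* if every $\Sigma^0_1$ sentence that it proves is true.

**Theorem 1.** *(L) holds if and only if HUGE is 1-consistent. This equivalence is provable in second-order arithmetic, and hence in ZFC.*

The new direction is from left to right. It follows from a quantitative statement.

**Theorem 2.** *Assume (L). Let $p,q$ be polynomials with coefficients in $\mathbb N$ such that HUGE proves*
$$\forall x\in\mathbb N\ \exists\vec z\in\mathbb N\ \ p(x,\vec z)=q(x,\vec z).$$
*Then there is $c$ such that, for every $n$, the equation $p(n,\vec z)=q(n,\vec z)$ has a solution with all $z_i\le F(cn+c)$.*

**Corollary 3.**

1. *If ZFC is consistent, it does not prove (L). The same holds for every consistent, recursively axiomatized theory between ZFC and HUGE.*
2. *If (L) holds, then $F$ eventually dominates every computable function that is provably total in HUGE.*

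*Proof.* Part 1 follows from Theorem 1 and Gödel's second incompleteness theorem.

For part 2, let $f$ be provably total and put $g(n)=1+\max\{f(m):m<(n+1)^2\}$. By the Matiyasevich–Robinson–Davis–Putnam (MRDP) theorem, the graph of $g$ is provably Diophantine. So Theorem 2 gives $g(n)\le F(cn+c)$. For large $m$ and $n=\lfloor\sqrt m\rfloor$ we get $f(m)<g(n)\le F(m)$. ∎

By [DJ], (L) is equivalent to the freeness of the subalgebra of $\varprojlim A_n$ generated by $1$, and to the existence of a nontrivial embedding algebra. These statements therefore have the same strength. Friedman [Fr2] has announced other combinatorial statements at the level of HUGE, designed for that purpose.

### Method

We define a proof calculus in which every negation and every contradiction carries a natural number, its *cost*. The calculus is consistent for a trivial reason: a contradiction reduces to a cheaper one. The Laver tables act on it, and their action lets us raise the cost allowed by a negation without changing the negated formula. This recovers classical logic (§§2–4).

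The resulting models have full bounded comprehension and carry elementary embeddings. They yield models of ZF (§5), and then models of ZFC with $n$-huge cardinals (§6). Counting costs proves Theorem 2 (§7). The converse is in §8.

Apart from arguments inside the formal theories, we use only countable structures and one arithmetical inductive definition. So the proof takes place in second-order arithmetic.

## 2. The Laver tables acting on $\mathbb N$

The material in this section is due to Laver and to Dougherty and Jech. We use the following facts from [DJ, §3].

Put $a\circ b=a*(b+1)-1$. Then $(A_n,\circ)$ is a monoid with identity $0$, and
$$0*a=a,\quad a*0=0,\quad (a\circ b)*c=a*(b*c),\quad a\circ b=(a*b)\circ a .$$
Reduction $A_{n+1}\to A_n$ respects both operations. The row of $a$ in $A_n$ has period $2^{o_n(a)}$, and $a*b=a*c$ in $A_n$ exactly when $b\equiv c\pmod{2^{o_n(a)}}$. We have $o_n(a)\le n$, with equality exactly when $a=0$ in $A_n$. Finally, $o_n(a)\le o_{n+1}(a)\le o_n(a)+1$.

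Both operations thus extend to the 2-adic integers. Write $\mathrm{id}$ for $0$ and $j$ for $1$, and let $M$ be the countable set they generate under $*$ and $\circ$. Powers in $M$ refer to $\circ$. Let $\operatorname{cr}(k)$ be the 2-adic valuation of $k$, and define
$$k(\xi)=\sup\{n:o_n(k)\le\xi\}\qquad(\xi\in\mathbb N\cup\{\infty\}).$$
The description of the rows gives
$$\operatorname{cr}(k*b-k*c)=k(\operatorname{cr}(b-c)).\tag{1}$$

**We assume (L) through the end of §7.**

**Lemma 4.** *Let $e,k,k'\in M$.*

1. *The monoid $M$ acts on $\mathbb N$ by strictly increasing maps. If $k\ne\mathrm{id}$, then $\operatorname{cr}(k)$ is the least number that $k$ moves.*
2. *$e\circ k=(e*k)\circ e$ and $\operatorname{cr}(e*k)=e(\operatorname{cr}k)$.*
3. *For all $\alpha,\beta\in\mathbb N$, some $k\in M$ has $\operatorname{cr}(k)=\alpha$ and $k(\alpha)\ge\beta$.*
4. *If $k\equiv k'\pmod{2^m}$, then $e*k\equiv e*k'\pmod{2^{e(m)}}$, and $k(\xi)=k'(\xi)$ whenever $k(\xi)<m$.*

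*Proof.* Parts 2 and 4 follow from the identities above and (1), which gives in particular $k(\xi)=\operatorname{cr}(k*2^\xi)$. It also follows that $(e\circ k)(\xi)=e(k(\xi))$.

The facts about $o_n$ show that $k(\xi)\ge\xi$, with equality exactly when $\xi<\operatorname{cr}(k)$. They also show that $k$ is strictly increasing as long as it is finite. By (L), $j$ takes only finite values on $\mathbb N$. This property is preserved by $\circ$. It is preserved by $*$ because
$$(e*k)(\xi)\le(e*k)(e(\xi))=e(k(\xi)).$$
This proves part 1.

Every positive integer lies in $M$, since $m*1=m+1$. For part 3, take a large $\circ$-power of the integer $2^\alpha$. ∎

Put $\kappa_i=j^i(0)=F(i)$ and $j_i=j^i*j$. By Lemma 4(2),
$$\operatorname{cr}(j_i)=\kappa_i,\qquad j_i(\kappa_l)=\kappa_{l+1}\quad(l\ge i).\tag{2}$$

## 3. A calculus with costs

### Objects

For $k\in M$ and $\xi\in\mathbb N$, the *atom* $[k,\xi]$ is a symbol recording the three data $\xi$, $k(\xi)$ and $k\bmod 2^{k(\xi)}$. Think of it as the restriction of $k$ to level $\xi$.

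Let $D$ be the set of *objects* built from atoms and from *numerals* (a separate copy of $\mathbb N$) by repeatedly forming finite tuples. The *height* $|a|$ of an object is the largest $k(\xi)$ over the atoms $[k,\xi]$ occurring in it, or $-1$ if there are none. Put $D_\xi=\{a:|a|<\xi\}$.

Let $M$ fix numerals, act componentwise on tuples, and act on atoms by
$$e[k,\xi]=[e*k,e(\xi)].$$
By Lemma 4 this is a well-defined monoid action, and $|ea|=e(|a|)$, where $e(-1)=-1$. Moreover,
$$k\equiv k'\!\!\pmod{2^m}\ \text{ and }\ k(|a|)<m\quad\Longrightarrow\quad ka=k'a.\tag{3}$$
It suffices to check this for an atom $a=[l,\xi]$. Then $k$ and $k'$ agree at $\xi$ and $l(\xi)$, and $k*l\equiv k'*l\pmod{2^m}$. In particular, $ka=a$ whenever $|a|<\operatorname{cr}(k)$.

### Formulas

There are infinitely many variables of each *sort* $\xi\in\mathbb N$, and there is a constant for each object. Terms are variables and constants. The atomic formulas are
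$$R(\vec t\,),\qquad s\mathrel\varepsilon t,\qquad C(t),$$
where $R$ names one of the basic relations listed below. The predicate $C$ will serve as a counter in §7. Formulas are built with $\wedge$, $\exists x$, and negations $\neg_\alpha$ for $\alpha\in\mathbb N$.

We regard formulas as objects, by writing them as nested tuples. Logical symbols, relation symbols and indices of variables are written as numerals. Each sort or subscript $\xi$ is written as the atom $[\mathrm{id},\xi]$. A constant is its object with a tag. Variables inside a constant do not count as occurrences in the formula.

Thus $eA$ is obtained from $A$ by applying $e$ to all sorts, subscripts and constants. The action commutes with substitution. The height $|x|$ of a variable is its sort.

The *basic relations* on $D$ are:

- equality;
- $\mathrm{App}(f,a,b)$: for some $k,\xi$, we have $f=[k,\xi]$, $a\in D_\xi$ and $b=ka$;
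- $\mathrm{Sub}(c,\vec a,b)$, one for each length of $\vec a$: we have $c=\langle x,\vec y,A\rangle$, where the distinct variables $x,\vec y$ include all free variables of the formula $A$, and $b=\langle x,A[\vec a/\vec y]\rangle$;
- for each polynomial equation over $\mathbb N$, the relation "$\vec a$ are numerals satisfying the equation".

By (3), the value $ka$ in the definition of App depends only on $f$ and $a$. Every basic relation is preserved by $M$: if $R(\vec a)$, then $R(e\vec a)$. For App, this is the identity $e(ka)=(e*k)(ea)$.

### Rules

A formula is *positive* unless it has the form $\neg_\alpha A$ or $C(t)$. Each positive sentence $P$ has a set $\operatorname{Alt}(P)$ of *alternatives*, which are finite sets of sentences.

- $R(\vec a)$ has the single alternative $\varnothing$ if it is true in $D$, and none otherwise.
- $A\wedge B$ has the single alternative $\{A,B\}$.
- $\exists xA$ has the alternatives $\{A[a/x]\}$ for $a\in D_{|x|}$.
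- $a\mathrel\varepsilon b$ has the single alternative $\{A[a/x]\}$ if $b=\langle x,A\rangle$, where $A$ is a formula with at most $x$ free and $a\in D_{|x|}$. Otherwise it has none.

If $\Delta\in\operatorname{Alt}(P)$, then $e\Delta\in\operatorname{Alt}(eP)$.

We define $\Gamma\vdash J$ inductively. Here $\Gamma$ is a finite set of sentences, and $J$ is a sentence or a symbol $\bot_\beta$, a contradiction of cost $\beta\in\mathbb N$. We put $e\bot_\beta=\bot_{e(\beta)}$. Commas denote unions.

- **(H)** If $A\in\Gamma$ and $k\in M$, then $\Gamma\vdash kA$.
- **(I+)** If $\Delta\in\operatorname{Alt}(P)$ and $\Gamma\vdash B$ for all $B\in\Delta$, then $\Gamma\vdash P$.
- **(E+)** Suppose $P$ is positive, $\Gamma\vdash P$ and $\alpha<\beta$. If $g\Gamma,\Delta\vdash\bot_{g(\alpha)}$ for all $g\in M$ and all $\Delta\in\operatorname{Alt}(gP)$, then $\Gamma\vdash\bot_\beta$.
- **(I¬)** If $\Gamma,A\vdash\bot_\alpha$, then $\Gamma\vdash\neg_\alpha A$.
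- **(E¬)** If $\Gamma\vdash\neg_\alpha A$, $\Gamma\vdash A$ and $\alpha<\beta$, then $\Gamma\vdash\bot_\beta$.

The cost of a derivable contradiction can always be increased.

**Lemma 5.** *Suppose $\Gamma\vdash J$.*

1. *$e\Gamma\vdash eJ$ for every $e\in M$.*
2. *If $\Gamma'\vdash A$ for every $A\in\Gamma$, then $\Gamma'\vdash J$.*

*Proof.* Part 1 is by induction on the derivation. For (H), use $e(kA)=(e*k)(eA)$. For (E+), the side premise needed at $g$ is the original side premise at $g\circ e$. The other cases are immediate.

We first prove part 2 in the special case that every member of $\Gamma$ has the form $kB$ with $B\in\Gamma'$. This relation between contexts is preserved when the same sentences are added to both. It is also preserved when $g$ is applied to both, since $g(kB)=(g*k)(gB)$. So the special case follows by induction on the derivation. It includes weakening.

For the general case, induct again. For (H), we know that $\Gamma'\vdash A$. Part 1 gives $k\Gamma'\vdash kA$, and the special case gives $\Gamma'\vdash kA$. For (E+), part 1 and weakening show that $g\Gamma',\Delta$ derives every member of $g\Gamma,\Delta$, so the induction hypothesis applies to the side premises. The case (I¬) is similar, and the others are immediate. ∎

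No contradiction is derivable from the empty context. Indeed, the first premise of its last rule would come from an introduction rule, and Lemma 5(2) would then give a cheaper contradiction. We use a refinement of this argument in §7.

## 4. Recovering classical logic

Reserve the variables of even index as *parameters*, which are never bound. A *statement* is a formula whose free variables are parameters and in which every subformula $\neg_\alpha A$ has $\alpha>|A|$.

An *instance* is a pair $\iota=(e,\sigma)$, where $e\in M$ and $\sigma$ assigns to each parameter $y$ an object in $D_{e(|y|)}$. The sentence $A^\iota$ is obtained from $eA$ by replacing each $ey$ with the constant $\sigma(y)$. For $g\in M$, the pair $g\iota=(g\circ e,g\circ\sigma)$ is an instance, and $A^{g\iota}=g(A^\iota)$.

A finite set $\Gamma$ of statements is *refutable at $\beta$* if
$$\Gamma^\iota\vdash\bot_{e(\beta)}\quad\text{for every instance }\iota=(e,\sigma).$$
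It is *refutable* if this holds for some $\beta$. Finite supersets of refutable sets are refutable. By (E¬), the set $\{A,\neg_\alpha A\}$ is refutable.

The next lemma is the central step.

**Lemma 6 (cut).** *Let $\neg_\alpha A$ be a statement. If $\Gamma,A$ and $\Gamma,\neg_\alpha A$ are refutable, then so is $\Gamma$.*

*Proof.* Let both be refutable at $\beta$. Choose $k$ with $\operatorname{cr}(k)=\alpha$ and $k(\alpha)\ge\beta$. Fix an instance $\iota=(e,\sigma)$. The first refutation and (I¬) give
$$\Gamma^\iota\vdash\neg_{e(k(\alpha))}A^\iota.\tag{4}$$
Put $g=e*k$. Since $|A^\iota|<e(\alpha)=\operatorname{cr}(g)$, we have $gA^\iota=A^\iota$. Also $g\circ e=e\circ k$. Applying $g$ to the second refutation therefore gives
$$g\Gamma^\iota,\ \neg_{e(k(\alpha))}A^\iota\ \vdash\ \bot_{e(k(\beta))}.$$
By (H) and (4), $\Gamma^\iota$ derives every sentence on the left. By Lemma 5(2), $\Gamma$ is refutable at $k(\beta)$. ∎

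**Lemma 7.** *Let $P_1,\dots,P_r\in\Gamma$ be positive. Suppose that for some $\beta$,*
$$\Gamma^\iota,\Delta_1,\dots,\Delta_r\vdash\bot_{e(\beta)}$$
*for all instances $\iota=(e,\sigma)$ and all $\Delta_i\in\operatorname{Alt}(P_i^\iota)$. Then $\Gamma$ is refutable.*

*Proof.* Fix $\iota$ and $\Delta_1,\dots,\Delta_{r-1}$, and apply (E+) to $P_r^\iota$ with the costs $e(\beta)<e(\beta+1)$. The side premises at $g$ are given by the hypothesis for $g\iota$ and $g\Delta_1,\dots,g\Delta_{r-1}$. This yields the hypothesis for $r-1$ and $\beta+1$. Induct on $r$. ∎

For a statement $B$, write $\Gamma\Rightarrow B$ if there are positive $P_1,\dots,P_r\in\Gamma$ such that
$$\Gamma^\iota,\Delta_1,\dots,\Delta_r\vdash B^\iota$$
for all $\iota$ and all $\Delta_i\in\operatorname{Alt}(P_i^\iota)$. In that case $\Gamma,\neg_\alpha B$ is refutable for $\alpha>|B|$, by (E¬) and Lemma 7. When checking $\Gamma\Rightarrow B$, we may assume that the basic relations in $\Gamma^\iota$ are true, because false ones have no alternatives.

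A *structure* is an increasing union $U=\bigcup_\xi U_\xi$ with interpretations of the constants and relation symbols, including $\varepsilon$ and $C$. Variables of sort $\xi$ range over $U_\xi$, every $\neg_\alpha$ is read as ordinary negation, and $=$ is identity. A structure is *good* if it is countable and no assignment in it satisfies a refutable set. In a good structure, every implication $\Gamma\Rightarrow B$ is valid.

**Lemma 8.** *Every finite set of statements that is not refutable is satisfied in some good structure.*

*Proof.* We follow Henkin's construction. Start with the given set and run through all statements, adding each one if the result is not refutable. When $\exists xA$ is added, also add $A[y/x]$ for a fresh parameter $y$ of sort $|x|$. This last step cannot make the set refutable: apply Lemma 7 to $\exists xA$, varying $\sigma(y)$. Let $\Sigma$ be the union.

By Lemma 6, for each statement $\neg_\alpha A$, exactly one of $A$ and $\neg_\alpha A$ lies in $\Sigma$. Hence $\Sigma$ is closed under $\Rightarrow$.

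Let $U_\xi$ consist of the parameters of sort at most $\xi$ and the constants from $D_\xi$. Substituting a member of $U_{|x|}$ for $x$ does not increase heights. We have
$$A,B\Rightarrow A\wedge B,\qquad A\wedge B\Rightarrow A,\qquad A\wedge B\Rightarrow B,$$
and $A[t/x]\Rightarrow\exists xA$ for $t\in U_{|x|}$. Interpret atomic statements by membership in $\Sigma$. By induction on the number of connectives and quantifiers, a statement is true exactly when it lies in $\Sigma$. The equality axioms are cases of $\Rightarrow$, so we may pass to the quotient by $=$.

Finally, let $\Gamma$ be refutable and $t_i\in U_{|y_i|}$. Every instance of $\Gamma[\vec t/\vec y]$ is an instance of $\Gamma$ with the same $e$. So $\Gamma[\vec t/\vec y]$ is refutable and is not contained in $\Sigma$. Thus the structure is good. ∎

## 5. From a good structure to a model of ZF

Fix a good structure $U$. A *bounded formula* is an ordinary first-order formula with sorted variables. It becomes a statement when we choose subscripts for its negations from the inside out. An element $z\in U$ *codes* the set $\{u:u\mathrel\varepsilon z\}$.

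**Lemma 9.**

1. *Each $U_\xi$ is transitive under $\varepsilon$.*
2. *Every subset of $U_\xi$ defined by a bounded formula with parameters is coded.*
3. *Each $k\in M\setminus\{\mathrm{id}\}$ induces a map $k:U\to U$ which sends $U_\xi$ into $U_{k(\xi)}$ and is the identity on $U_{\operatorname{cr}(k)}$. Its restriction to each $U_\xi$ is boundedly definable. For bounded $A$ without constants,*
$$A(\vec a)\iff(kA)(k\vec a),$$
*where $kA$ has each sort $\xi$ replaced by $k(\xi)$.*
4. *The arithmetical relations define a commutative semiring $\mathrm{Num}\subseteq U_0$, in which each polynomial equation has its usual meaning.*

*Proof.* (1) If $a\mathrel\varepsilon b$ has an alternative, then $|a|<|b|$. So $u\mathrel\varepsilon z\Rightarrow\exists x\,(x=u)$ when $|x|=|z|$.

(2) Given $A(x,\vec y)$, let $c=\langle x,\vec y,A\rangle$. Take $z,z'$ of sort $|c|+1$, $w$ of sort $|x|$, and $u$ of any sort. Then
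$$\begin{aligned}
&\Rightarrow\ \exists z'\,\mathrm{Sub}(c,\vec y,z'),\\
\mathrm{Sub}(c,\vec y,z),\ A[w/x]\ &\Rightarrow\ w\mathrel\varepsilon z,\\
\mathrm{Sub}(c,\vec y,z),\ u\mathrel\varepsilon z\ &\Rightarrow\ \exists x\,(x=u\wedge A).
\end{aligned}$$
Indeed, in an instance $(e,\sigma)$, the unique object satisfying Sub is $\langle ex,(eA)[\sigma\vec y/e\vec y]\rangle$. Its height is at most $e(|c|)$. All three implications now follow from the definition of Alt, using (H) and (I+).

(3) For $a\in U_\xi$, let $ka$ be the $b$ such that $\mathrm{App}([k,\xi],a,b)$. The following are direct cases of $\Rightarrow$: such a $b$ exists in $U_{k(\xi)}$; it is unique and independent of $\xi$; and $b=a$ if $\xi\le\operatorname{cr}(k)$. For the last of these, use $\operatorname{cr}(e*k)=e(\operatorname{cr}k)$.

For fresh $y_i$ of sort $k(|x_i|)$ we also have
$$A(\vec x),\ \{\mathrm{App}([k,|x_i|],x_i,y_i)\}_i\ \Rightarrow\ (kA)(\vec y).$$
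To see this, take an instance $\iota=(e,\sigma)$ in which the App sentences are true. Then $\sigma(y_i)=(e*k)\sigma(x_i)$. So the instance of the conclusion is exactly $(e*k)(A^\iota)$, and (H) applies. Applying this to the negation of $A$ gives the reverse implication.

(4) Let Num be defined by the equation $x+0=x$. Numerals have height $-1$ and are fixed by $M$. So the inclusion $\mathrm{Num}\subseteq U_0$, the totality of addition and multiplication, and all true Horn implications between polynomial equations and equalities are cases of $\Rightarrow$. These give the assertion. ∎

The next lemma supplies the power set axiom.

**Lemma 10.** *Every coded subset of $U_\xi$ has a code in $U_{\xi+1}$.*

*Proof.* Let $z\in U_\eta$ code $X\subseteq U_\xi$, where $\eta>\xi$. Choose $k$ with $\operatorname{cr}(k)=\xi+1$ and $k(\xi+1)\ge\eta$. By Lemma 9(1) and (3), $kz$ codes a subset of $U_\xi$. Since $k$ fixes $U_\xi$ pointwise, that subset is $X$. So $kz$ has the same $\varepsilon$-members as some element of $U_{k(\xi+1)}$, namely $z$. This is a bounded assertion, by transitivity. Pulling it back along $k$ shows that $z$ has the same members as some element of $U_{\xi+1}$. ∎

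Call $(N,j)$ a *whole pair* if $N$ is a countable, possibly ill-founded model of ZF, the map $j:N\to N$ is elementary, and there is a cofinal sequence $\theta_0<\theta_1<\cdots$ of ordinals of $N$ such that
$$j\restriction V_{\theta_0}=\mathrm{id},\qquad j(\theta_i)=\theta_{i+1},\qquad V_{\theta_i}\prec N,\qquad j\restriction V_{\theta_i}\in N.$$
This is a choiceless form of the weak wholeness axiom in [Ha].

A subset of Num is *inductive* if it contains $0$ and is closed under adding $1$. Let $I$ be the intersection of all coded inductive subsets of Num. By Lemma 10, $I$ is defined in every good structure by the same bounded formula:
$$\text{no }z\in U_1\text{ codes an inductive subset of Num that omits }x.\tag{5}$$

**Proposition 11.** *There are a whole pair $(N,j)$ and a semiring homomorphism $h:\omega^N\to\mathrm{Num}$ with range $I$.*

*Proof.* Put $W_i=U_{\kappa_i}$, and consider these as structures for $\varepsilon$ and $=$. By (2) and Lemma 9(3), applied to $j_i$, we have $W_i\prec W_{i+1}$. Hence $W_i\prec U$. Since each $j:W_i\to W_{i+1}$ is elementary, so is $j:U\to U$. Any subset of $W_i$ that is definable in $(U,\varepsilon)$ with parameters is definable in some $W_l$, and so is coded.

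*Extensionality.* We take a quotient by bisimulation, as in Friedman [Fr1]. Call $p$ a *pair of $a,b$* if $p$ codes $\{u,v\}$ for some $u$ coding $\{a\}$ and some $v$ coding $\{a,b\}$. Then $p$ determines $(a,b)$. Any $a,b\in W_i$ have a pair in $U$, hence one in $W_i$. So every boundedly definable relation on $W_i$ is coded by a set of pairs from $W_i$.

A *bisimulation* is a relation $R$ such that, whenever $aRb$, each member of $a$ is related to a member of $b$, and each member of $b$ has a member of $a$ related to it. Write $a\approx b$ if some coded bisimulation relates $a$ to $b$.

The identity on $W_i$ is a coded bisimulation, and coded bisimulations are closed under converse and composition. So $\approx$ is a definable equivalence relation, and it is itself a bisimulation. If $a,b\in W_i$ have the same members up to $\approx$, then $({\approx}\cap W_i^2)\cup\{(a,b)\}$ is a coded bisimulation, so $a\approx b$.

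Let $\bar U=U/{\approx}$, where the members of $[b]$ are the classes of the $\varepsilon$-members of $b$. We have shown that $\bar U$ is extensional.

*The other axioms.* Separation holds in $\bar U$ because definable subsets of $W_i$ are coded. The image $\bar W_i$ of $W_i$ is a transitive set of $\bar U$ and an elementary submodel, and these sets exhaust $\bar U$. This gives Pairing, Union, Collection and Infinity. If $a\in W_i$, every subset of $[a]$ is the class of a code for a subset of $W_i$. By Lemma 10 it lies in $\bar W_{i+1}$. This gives Power Set.

Let $N$ be the class $\bigcup_\alpha V_\alpha$ of $\bar U$. Then $N\models\mathrm{ZF}$. By transitivity and elementarity, $\bar W_i\cap N=V^N_{\theta_i}\prec N$ for ordinals $\theta_i$ that are cofinal in $N$.

*The embedding.* The map $j$ induces an elementary embedding of $\bar U$, and hence of $N$. It fixes $\bar W_0$ pointwise. By Lemma 9(3), it sends a code of $W_i$ to a code of $W_{i+1}$. So $j(\theta_i)=\theta_{i+1}$, and cofinality forces $\theta_i<\theta_{i+1}$. The graph of $j\restriction W_i$ is coded, so $j\restriction V_{\theta_i}\in N$.

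*Arithmetic.* By Lemma 9(2), every boundedly definable subset of $\omega^N$ belongs to $N$. So $\omega^N$ satisfies induction for such subsets.

Let $O=\{a\in W_0:[a]\in\omega^N\}$. Consider the coded relations $R\subseteq O\times\mathrm{Num}$ that contain $(a,0)$ whenever $[a]=0$, and contain $(b,u+1)$ whenever they contain $(a,u)$ and $[b]=[a]+1$. Their intersection is boundedly definable, by Lemma 10. The usual proof of Dedekind's recursion theorem shows that it induces a function $h$ with $h(0)=0$ and $h(n+1)=h(n)+1$.

By induction, $h$ preserves addition and multiplication and takes values in $I$. Its range is coded and inductive, so it equals $I$. ∎

## 6. Adding choice

**Proposition 12.** *If $(N,j)$ is a whole pair, then every finite part of HUGE has a model with the same natural numbers as $N$.*

We use Woodin's method of forcing choice ([Wo]; see [Go, §6.3]), followed by a standard master condition argument (compare [Ha]). We give the proof because our hypothesis differs from theirs. In this section Greek letters denote ordinals of $N$. Generic filters exist because $N$ is countable.

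The principle $\mathrm{DC}_\mu$ says the following. If $\Phi$ assigns a nonempty subset of $X$ to each member of $X^{<\mu}$, then some $f:\mu\to X$ has $f(\xi)\in\Phi(f\restriction\xi)$ for all $\xi<\mu$. An ordinal $\gamma>\omega$ is *inaccessible* if no $V_\alpha$ with $\alpha<\gamma$ maps cofinally into $\gamma$. We use three standard facts of ZF.

- If AC fails, there is a least $\mu$ for which $\mathrm{DC}_\mu$ fails, and it is a regular cardinal [Je, Ch. 8].
- For this $\mu$, a ${<}\mu$-closed forcing adds no sequences of ground-model sets of length less than $\mu$, and it preserves $\mathrm{DC}_\nu$ for $\nu<\mu$. (Use $\mathrm{DC}_\nu$ to choose descending conditions together with names.)
- If $\gamma$ is inaccessible, a forcing in $V_\gamma$ preserves this, and $V[g]_\gamma=V_\gamma[g]$.

In a whole pair, $\theta_0$ is inaccessible, since $j$ fixes every map $V_\alpha\to\theta_0$ with $\alpha<\theta_0$. Hence every $\theta_i$ is inaccessible. If $g$ is generic for a forcing in $V_{\theta_0}$, then $j$ lifts to $N[g]$ and gives a whole pair again.

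For regular $\mu$, let $\operatorname{Col}(\mu,\delta)$ consist of the partial functions $p$ on $\mu\times\delta$ of size less than $\mu$ with $p(\xi,\gamma)\in V_{\gamma+1}$, ordered by extension. It is closed under directed unions of fewer than $\mu$ conditions. It makes each $V_{\gamma+1}$, for $\gamma<\delta$, a surjective image of $\mu$.

**Lemma 13.** *In every set-generic extension of $N$, if $\mu$ is least such that $\mathrm{DC}_\mu$ fails, then $\operatorname{Col}(\mu,\delta)$ forces $\mathrm{DC}_\mu$ for some $\delta>\mu$.*

*Proof.* A forcing giving a counterexample could be found in $V_{\theta_0}\prec N$. Such a forcing preserves whole pairs, so it suffices to treat $N$ itself. Since $\mu$ is definable, $\mu<\theta_0$. We show that $\delta=\theta_0$ works.

Otherwise, some condition forces that $(X,\Phi)$ is a counterexample to $\mathrm{DC}_\mu$. We may take the names in $V_{\theta_1}\prec N$. Let $g'$ be generic for $\operatorname{Col}(\mu,\theta_1)$ below this condition, and let $g$ be its restriction to $\operatorname{Col}(\mu,\theta_0)$. Then $j$ lifts to $j:N[g]\to N[g']$, and $j\restriction X\in N[g']$.

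The elements of $X$ have names in a set $T\in V_{\theta_1}$, which is well-orderable in $N[g']$. So $X$ is well-orderable there. Moreover, a sequence from $X$ of length less than $\mu$ in $N[g']$ comes from a sequence from $T$. The latter lies in $N$ by closure, so the former lies in $N[g]$.

We can therefore build $f:\mu\to X$ in $N[g']$ with $f(\xi)\in\Phi(f\restriction\xi)$ for all $\xi<\mu$. Since $j(f\restriction\xi)=(j\circ f)\restriction\xi$, the function $j\circ f$ is a solution for $(jX,j\Phi)$. This contradicts elementarity. ∎

*Proof of Proposition 12.* Define an iteration $(\mathbb P_\alpha)$ in $N$. At stage $\alpha$, let $\mu_\alpha$ be the least failure of DC in $N[G_\alpha]$, and force with $\operatorname{Col}(\mu_\alpha,\delta)$ for the least $\delta$ given by Lemma 13. If AC holds, force trivially. In that case all later stages are trivial too, and we ignore them below. Names that are forced to be equal are identified, using Scott's trick.

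Call $\gamma$ *closed* if it is inaccessible and $\mathbb P_\alpha\in V_\gamma$ for all $\alpha<\gamma$. Take direct limits at closed ordinals and inverse limits elsewhere. The iteration is definable. So each $\theta_i$ is closed, $\mathbb P_{\theta_i}\subseteq V_{\theta_i}$, and $j(\mathbb P_{\theta_i})=\mathbb P_{\theta_{i+1}}$.

*Step 1: lower bounds.* In $N[G_\alpha]$, let $(p_s)_{s\in S}$ be a directed family in the tail forcing $\mathbb P_{[\alpha,\beta)}$. We claim that it has a lower bound under the following two assumptions.

- (i) $S\subseteq S'\in N$, where $S'\in V_\gamma$ for every closed $\gamma\in(\alpha,\beta]$.
- (ii) At each coordinate $\eta$, the set $\{p_s(\eta):s\in S\}$ is forced to be well-orderable of size less than $\mu_\eta$.

Fix a name for the family. For each $\eta$ in the support of a possible value of some $p_s$, let $q(\eta)$ name $\bigcup_sp_s(\eta)$ if this is a condition, and $\varnothing$ otherwise. The possible values are indexed by a subset of $\mathbb P_\alpha\times S'$. So, by (i) and inaccessibility, the support of $q$ is bounded below every closed $\gamma\in(\alpha,\beta]$. Thus $q$ is a condition. Directedness and (ii) show, by induction on the coordinates, that it is a lower bound.

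*Step 2: choice.* If $\gamma>\alpha$ is closed, then $\mu_\alpha<\gamma$, because $\mathbb P_{\alpha+1}\in V_\gamma$. Step 1 now shows, by induction on $\beta$, that $\mathbb P_{[\alpha,\beta)}$ is ${<}\mu_\alpha$-closed and hence that $\mu_\beta\ge\mu_\alpha$. Also $\mu_{\alpha+1}>\mu_\alpha$. Therefore $\mu_\alpha\ge\alpha$.

Stage $\gamma$ makes $N[G_\gamma]_\gamma$ well-orderable of size at most $\mu_\gamma$, and later stages add no subsets of it. By induction on $\gamma$,
$$N[G_\beta]_\gamma=N[G_\gamma]_\gamma,\quad\text{and this set has size at most }\mu_\gamma\text{ in }N[G_\beta]\qquad(\gamma<\beta).\tag{6}$$
If $\gamma<\theta_i\le\beta$, then any map in $N[G_\beta]$ from this set to $\theta_i$ already lies in $N[G_{\gamma+1}]$, and so is bounded. Thus $\theta_i$ remains inaccessible, and $N[G_\beta]_{\theta_i}\models\mathrm{ZFC}$.

*Step 3: lifting.* We choose generics $G_{\theta_1}\subseteq G_{\theta_2}\subseteq\cdots$ such that $j[G_{\theta_{i-1}}]\subseteq G_{\theta_i}$. For $i=1$ this is automatic. Given $G_{\theta_i}$, consider the directed family
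$$j(p)\restriction[\theta_i,\theta_{i+1})\qquad(p\in G_{\theta_i}).$$
Condition (i) holds with $S'=\mathbb P_{\theta_i}$. For $\eta>\theta_i$, condition (ii) holds by (6). At $\eta=\theta_i$, the value $j(p)(\theta_i)$ depends only on $p(\theta_{i-1})$. These names range over a set in $V_{\theta_i}$, so (6) gives (ii) again. Choose $G_{\theta_{i+1}}$ to contain a lower bound.

Now $j$ lifts to a map $N[G_{\theta_{n+1}}]\to N[G_{\theta_{n+2}}]$ whose restrictions to sets belong to the target model. By (6), the ZFC model $N[G_{\theta_{n+3}}]_{\theta_{n+3}}$ contains an elementary embedding $j:V_{\theta_{n+1}}\to V_{\theta_{n+2}}$ with critical sequence $\theta_0,\dots,\theta_{n+1}$. In that model the ultrafilter
$$\{Y\subseteq\mathcal P(\theta_n):j[\theta_n]\in j(Y)\}$$
witnesses that $\theta_0$ is $n$-huge, by the usual ultrafilter characterization [Ka, Theorem 24.8]. Forcing has not changed the natural numbers. ∎

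## 7. Proof of Theorem 2

Suppose that HUGE proves $\forall x\,\exists\vec z\,E(x,\vec z)$, where $E$ is the equation $p=q$. By Propositions 11 and 12, every good structure satisfies
$$\forall x\in I\ \exists\vec z\in I\ E(x,\vec z).\tag{7}$$

Greek letters again denote natural numbers, and the displayed variables below have sort $0$. Write (5) as a statement $I(x)=\neg_\alpha B(x)$, where $\alpha=\kappa_i>|B|$. Let $\mathrm{Suc}(u,v)$ be the basic relation $v=u+1$. Define
$$\begin{aligned}
S&=\neg_2\,\exists u\,\exists v\,\bigl(\mathrm{Suc}(u,v)\wedge C(u)\wedge\neg_1C(v)\bigr),\\
Q(x)&=\neg_1\,\exists\vec z\,\bigl(E(x,\vec z)\wedge\textstyle\bigwedge_lC(z_l)\bigr).
\end{aligned}$$
None of the following sets is satisfied in a good structure:
$$\{B(0)\},\qquad\{I(x),\mathrm{Suc}(x,y),B(y)\},\qquad\{I(x),C(0),S,Q(x)\}.$$
For the first two, this is because $I$ is inductive. For the third, $C(0)$ and $S$ make $C\cap\mathrm{Num}$ a coded inductive set. It then contains $I$, and $Q(x)$ contradicts (7).

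By Lemma 8, all three sets are refutable, say at $\beta=\kappa_{i+d}$ with $d\ge1$. Put $e=j_i^{\,d}$. By (2), we have $eI(m)=\neg_\beta B(m)$ for every numeral $m$. So the first two refutations give
$$\vdash eI(0),\qquad I(m)\vdash eI(m+1).$$
By Lemma 5 and induction, $\vdash e^{n+1}I(n)$ for every $n$.

The third refutation gives $I(n),C(0),S,Q(n)\vdash\bot_\beta$. Apply $e^{n+1}$, and then use (H) and Lemma 5(2). We obtain
$$C(0),S,Q(n)\vdash\bot_{\kappa_{i+(n+2)d}}.\tag{8}$$

Fix $n$, and put $\Gamma_r=\{S,Q(n),C(0),\dots,C(r)\}$.

**Lemma 14.** *If $\Gamma_r\vdash\bot_\gamma$, then $E(n,\vec z)$ has a solution with all $z_l\le r+\gamma$.*

*Proof.* No member of $\Gamma_r$ is positive. So a positive sentence can be derived from $\Gamma_r$ only by (I+). Also, $\Gamma_r\vdash C(a)$ only if $a$ is a numeral at most $r$. We induct on $\gamma$, for all $r$ at once, and consider the last rule of the derivation.

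Suppose it is (E+). Its premise $P$ comes from (I+), so $\Gamma_r$ derives all members of some $\Delta\in\operatorname{Alt}(P)$. The side premise for $g=\mathrm{id}$ and $\Delta$, together with Lemma 5(2), gives a cheaper contradiction from $\Gamma_r$. The induction hypothesis applies.

Otherwise the last rule is (E¬), with premises $\neg_\eta A$ and $A$, where $\eta<\gamma$. There are three cases.

- The sentence $\neg_\eta A$ comes from (I¬). Then Lemma 5(2) gives $\Gamma_r\vdash\bot_\eta$, and the induction hypothesis applies.
- It is $kQ(n)$, obtained by (H). Unwinding the introductions in the derivation of $A$ gives a true solution $\vec z$ with $\Gamma_r\vdash C(z_l)$ for all $l$. So $z_l\le r$.
- It is $kS$, obtained by (H). Unwinding gives $u\le r$ such that $\Gamma_r\vdash\neg_{k(1)}C(u+1)$. This sentence is not an image of a member of $\Gamma_r$, so it comes from (I¬). Hence $\Gamma_{r+1}\vdash\bot_{k(1)}$. Since $k(1)<k(2)=\eta<\gamma$, the induction hypothesis gives a solution bounded by $r+1+k(1)\le r+\gamma$. ∎

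Apply Lemma 14 to (8). Since $\kappa_m=F(m)$, this proves Theorem 2 with $c=i+2d$. ∎

By MRDP, every $\Sigma^0_1$ sentence is provably equivalent to the solvability of a polynomial equation. So Theorem 2, with a dummy variable $x$, shows that (L) implies the 1-consistency of HUGE.

## 8. The converse

We no longer assume (L). The next proposition is a form of Laver's observation recorded in [DJ, §9]. For completeness we prove it, using Dougherty's version [Do2, Theorem 2.2] of Steel's argument.

**Proposition 15 (ZFC).** *If there is an $(n+3)$-huge cardinal, then the row of $1$ has period at least $n$ in some Laver table.*

*Proof.* Let $j$ be an $(n+3)$-huge embedding with critical sequence $(\lambda_i)$. Put $\theta=\lambda_{n+1}$ and $\delta=\lambda_{n+2}$. These are inaccessible, and $V_\delta\prec V_{\lambda_{n+3}}$.

Here an *embedding* means an elementary map $k:V_\alpha\to V_\beta$ with limit ordinals $\theta<\alpha\le\beta<\delta$. Its *trace* is
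$$\bar k=\{(x,y)\in V_\theta^2:x\in k(y)\}.$$
Let $\mathcal T$ be the set of relations that are traces of embeddings with arbitrarily large $\alpha<\delta$. Reflecting the restrictions of $j$ into $V_\delta$ shows that $\bar j\in\mathcal T$. Let $\mathbf 0$ be the trace of the identity. Define
$$R*R'=\{z\in V_\theta:(z,R'\cap V_\eta)\in R\text{ for some }\eta<\theta\}.$$
If $k\in\operatorname{dom}(e)$, then $e(k)$ is an embedding with trace $\bar e*\bar k$. So $\mathcal T$ is closed under $*$, and $\mathbf 0*R=R$. The operation is left distributive, because $e(k(l))=e(k)(e(l))$ for suitably nested representatives.

Let $T_\eta(k)$ be the set of defined values $k(f)(s)$, where $f,s\in V_\eta$ and $f$ is an ordinal-valued function. The order type $\rho(\bar k)$ of $T_\theta(k)$ depends only on the trace, since the trace decides definedness and all comparisons between these values. We claim that
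$$\bar e\ne\mathbf 0\quad\Longrightarrow\quad\rho(\bar e*\bar k)<\rho(\bar e).$$

Choose representatives with $k\in\operatorname{dom}(e)$. Some $\eta<\theta$ has $e(\eta)\ge\theta$. Otherwise the critical sequence of $e$ would be bounded below $\theta$, contrary to Kunen's theorem. Let $\tau<\theta$ be the order type of $T_\eta(k)$. Let $H\in V_\theta$ send each relevant $(f,s)\in V_\eta^2$ to the position of $k(f)(s)$ in $T_\eta(k)$. By elementarity,
$$e(k)(f)(s)\longmapsto e(H)(f,s)$$
is an order embedding of $T_\theta(e(k))$ into $T_\theta(e)\cap e(\tau)$. Since $e(\tau)\in T_\theta(e)$, the claim follows.

Put $g_1=\bar j$ and $g_{a+1}=g_a*g_1$. By the claim, some first $g_r$ equals $\mathbf 0$, and $g_1,\dots,g_r$ are distinct. We have $g_a*g_{b+1}=(g_a*g_b)*g_{a+1}$. Induction downward on $a<r$ and upward on $b$ shows that $g_a*g_b=g_c$ for some $c$ with $a<c\le r$.

We thus have a left distributive operation on $\{1,\dots,r\}$ with $a*1\equiv a+1\pmod r$. Such an operation exists only when $r$ is a power of $2$, and it is then a Laver table [De2, Ch. X].

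Its first row contains $g_1*g_1,\ g_1*(g_1*g_1),\dots$. The first $n$ of these are traces of embeddings with the distinct critical points $\lambda_1,\dots,\lambda_n<\theta$. So the row has at least $n$ different entries. ∎

For each $n$, HUGE therefore proves the $\Sigma^0_1$ sentence "the row of $1$ has period at least $n$ in some Laver table". If HUGE is 1-consistent, all these sentences are true. The periods are nondecreasing, so (L) holds. This completes the proof of Theorem 1. ∎

## References

- [AI] J. P. Aguilera and M. Iannella, *Non-dyadic Laver algebras*, arXiv:2610.06106.
- [De1] P. Dehornoy, *Braid groups and left distributive operations*, Trans. Amer. Math. Soc. 345 (1994).
- [De2] P. Dehornoy, *Braids and Self-Distributivity*, Birkhäuser, 2000.
- [Do1] R. Dougherty, *Critical points in an algebra of elementary embeddings*, Ann. Pure Appl. Logic 65 (1993).
- [Do2] R. Dougherty, *Critical points in an algebra of elementary embeddings, II*, arXiv:math/9503204.
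- [DJ] R. Dougherty and T. Jech, *Finite left-distributive algebras and embedding algebras*, Adv. Math. 130 (1997); arXiv:math/9209202.
- [Fr1] H. Friedman, *The consistency of classical set theory relative to a set theory with intuitionistic logic*, J. Symbolic Logic 38 (1973).
- [Fr2] H. Friedman, *Pi01 Incompleteness/SRP, HUGE*, FOM posting 653, February 2016.
- [Go] G. Goldberg, *Even ordinals and the Kunen inconsistency*, arXiv:2006.01084.
- [Ha] J. D. Hamkins, *The wholeness axioms and V=HOD*, Arch. Math. Logic 40 (2001).
- [Je] T. Jech, *The Axiom of Choice*, North-Holland, 1973.
- [Ka] A. Kanamori, *The Higher Infinite*, 2nd ed., Springer, 2003.
- [La] R. Laver, *On the algebra of elementary embeddings of a rank into itself*, Adv. Math. 110 (1995).
- [Qi] R. Qi, *Notes on Laver tables*, arXiv:2501.06733.
- [Wo] W. H. Woodin, *Suitable extender models I*, J. Math. Log. 10 (2010).
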